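\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{re}[teo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\Y}{\mathcal Y}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\Z}{\mathcal Z}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\V}{\mathcal V}
\newcommand{\C}{\mathcal C}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\br}[2]{[\![#1,#2]\!]}

\title[Scattering for $k$-dgBO at every subcritical regularity]{Large data scattering for the defocusing $k$-dispersion generalized Benjamin-Ono equation at every subcritical regularity}
\author{Claude}
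\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the defocusing $k$-dispersion generalized Benjamin-Ono equation with even $k\geq4$ and dispersion exponent $\alpha\leq2$, whenever it is mass-supercritical and energy-subcritical. We prove that every datum in $H^s$, with $s$ above the scaling exponent, gives rise to a global solution that scatters in $H^s$ and obeys polynomial bounds. At the scaling exponent we obtain scattering under a subpolynomial condition on the high frequencies. The proof combines global bilinear estimates with an a priori form of Tao's monotonicity formula.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns real-valued solutions of
\begin{equation}\label{eq}
\partial_tu+D^\alpha\partial_xu+\partial_x(u^{k+1})=0,\qquad u(0)=u_0,\qquad (t,x)\in\R\times\R,
\end{equation}
where $D^\alpha$ is the Fourier multiplier with symbol $|\xi|^\alpha$. The cases $\alpha=2$ and $\alpha=1$ are the generalized Korteweg-de Vries (gKdV) and Benjamin-Ono (gBO) equations. We write $V_\alpha(t)=e^{-tD^\alpha\partial_x}$. Smooth solutions conserve the mass and the energy,
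\[
M[u]=\int u^2\,dx,\qquad E[u]=\int\frac12|D^{\frac\alpha2}u|^2+\frac{u^{k+2}}{k+2}\,dx .
\]
The scaling $u^{(\lambda)}(t,x)=\lambda^{-\alpha/k}u(\lambda^{-\alpha-1}t,\lambda^{-1}x)$ preserves the equation and the norm of $\dot H^{s_c}$, where $s_c=\frac12-\frac\alpha k$. We assume throughout that
\begin{equation}\label{range}
k\geq4\text{ is even},\qquad \frac k{k+2}<\alpha\leq2,\qquad (k,\alpha)\neq(4,2).
\end{equation}
For such $k$ and $\alpha\le2$, this says exactly that $0<s_c<\alpha/2$. The excluded pair is the mass-critical gKdV equation, for which Dodson \cite{DoK} proved scattering in $L^2$.

The problem is locally well-posed in $H^s$ for $s\geq s_c$, by Vento \cite{Ve} when $\alpha=1$ and by Campos, Linares and Santos \cite{CLS1} when $1<\alpha\leq2$. The large data theory has required more regularity. Scattering in the energy space $H^{\alpha/2}$ is due to Farah, Linares, Pastor and Visciglia \cite{FLPV} for gKdV and to Kim and Kwon \cite{KK} for gBO, both with $k\geq6$. For $1<\alpha\leq2$ and even $k\geq4$ it is the main theorem of Campos, Linares and Santos \cite{CLS2}. These proofs use compactness and give no explicit bound. Below the energy space, Farah, Linares and Pastor \cite{FLP} obtained global existence for gKdV when $s>4(k-1)/(5k)$.

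We lower the regularity in the theorem of \cite{CLS2} from $\alpha/2$ to any $s>s_c$, lower the dispersion from $\alpha>1$ to the energy-critical threshold, and make the bounds polynomial.

\begin{teo}\label{main}
Assume \eqref{range} and let $s>s_c$. For every $u_0\in H^s(\R)$ there are a solution $u\in C(\R;H^s)\cap L^{k+4}(\R^2)$ of \eqref{eq} and $u_0^\pm\in H^s$ such that
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\|u(t)-V_\alpha(t)u_0^\pm\|_{H^s}=0 .
\end{equation}
Moreover, for some $C=C(\alpha,k,s)$,
\[
\sup_t\|u(t)\|_{H^s}+\|u\|_{L^{k+4}(\R^2)}\leq C(1+\|u_0\|_{H^s})^C .
\]
If $\alpha\geq1$ or $s>3/2$, then $u$ is the solution given by the local theory, and \eqref{eq} is globally well-posed in $H^s$.
\end{teo}

In particular, the theorem covers gBO with $k=4$, which was left open in \cite{KK}. It follows from a statement that also applies in the critical space.

\begin{teo}\label{crit}
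Assume \eqref{range} and let $s\geq s_c$. There are $\Gamma$ and $C$, depending on $\alpha,k,s$, with the following property. If $u_0\in H^s$ and, for some $N_0\geq2$,
\begin{equation}\label{tail}
\|u_0\|_{L^2}\leq N_0,\qquad \|P_{>N_0}u_0\|_{\dot H^{s_c}}\leq e^{-\Gamma\sqrt{\log N_0}},
\end{equation}
then the conclusions of Theorem \ref{main} hold, with the bound $C\|u_0\|_{H^s}+N_0^C$.
\end{teo}

With $s=s_c$, this applies to all data, of any size, such that $\av\xi^{s_c}e^{\Gamma\sqrt{\log\av\xi}}\,\widehat{u_0}\in L^2$.

The proof has two main ingredients. The first is a recursion for global bilinear norms of the high frequencies, with constants independent of the mass (Section \ref{s3}). It belongs to the $I$-method of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, combined with induction on frequency as in Dodson \cite{DoR}. The bilinear estimates come from interaction identities as in Planchon and Vega \cite{PV}. We take the division of symbols and the uniformity in translations from Ifrim and Tataru \cite{IT}. For Schr\"odinger equations, almost critical results were recently obtained along related lines by Su and Zhao \cite{SZ}, whose bilinear estimate also uses the energy of the low frequencies, and in \cite{2D}.

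The second ingredient is a polynomial bound in $L^{k+4}_{t,x}$, which starts the recursion (Section \ref{s4}). It rests on the monotonicity formula of Tao \cite{Ta}, extended to fractional dispersion in \cite{KK,CLS2}. In those works the localization errors are small at each time, but are not shown to be integrable in time. We show that the leading error has a favorable sign, and that the others can be absorbed.

Section \ref{s5} combines the two ingredients and proves scattering for $k\geq6$. When $k=4$, narrow wave packets follow the mass-critical Schr\"odinger equation, as was observed for gKdV in \cite{Ta,KKSV}. Section \ref{s6} treats them with Dodson's theorem \cite{DoS}. We do not use the scattering theorem of \cite{CLS2}.

\begin{re}
We do not know whether \eqref{tail} can be removed when $s=s_c$. If the high frequencies have size $\eps$, the recursion gains only $\exp(-c\log^2\eps)$, and this has to compensate a power of $N_0$.
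\end{re}

\begin{re}
When $\alpha<1$ and $s\leq3/2$, our solution is a limit of smooth solutions, and we make no claim of uniqueness.
\end{re}

\section{Notations and preliminaries}\label{s2}
Put $p=k+1$, $\omega(\xi)=\xi|\xi|^\alpha$ and $\sigma=\alpha-2s_c\in(0,2)$. Constants $C,c>0$ may depend on $\alpha,k,s$ and may change from line to line, also in exponents. We write $\|\cdot\|_q$ for space-time norms and $f^y(x)=f(x+y)$.

Fix an even smooth $\varphi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, such that $\sqrt{1-\varphi^2}$ is smooth. Let $P_m$ be the multiplier with symbol $m$, and let $P_{\leq\lambda}$ have symbol $\varphi(\xi/\lambda)$. Set $u_{\leq\lambda}=P_{\leq\lambda}u$, $u_{>\lambda}=P_{>\lambda}u=u-u_{\leq\lambda}$ and $u_\lambda=u_{\leq\lambda}-u_{\leq\lambda/2}$. The letters $\lambda,\mu,\nu$ denote dyadic numbers. We write $u_\lambda=z_\lambda+\bar z_\lambda$, where $z_\lambda$ has positive frequencies.

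The symbol $L(f_1,\dots,f_n)$ stands for an integral of $f_1^{y_1}\cdots f_n^{y_n}$ against a measure in $y$ of total variation $O(1)$. We call such an integral a \emph{superposition}. Multilinear multipliers with symbol in $C_c^\infty$ are of this form. So is $P_{m\varphi}$ if $m$ is homogeneous of degree $\beta>0$, since its kernel is $O(\av y^{-1-\beta})$.

\begin{lem}\label{cur}
Let $\beta>0$, let $f,g$ have frequencies in $[-\mu,\mu]$, and let $K$ be the kernel of $D^\beta P_{\leq\mu}$. Then $fD^\beta g_x+gD^\beta f_x=\partial_xJ_\beta(f,g)$, where
\[
J_\beta(f,g)=(\beta+1)\int_0^1\!\!\int K(y)f^{\tau y}g^{-(1-\tau)y}\,dy\,d\tau=\mu^\beta L(f,g).
\]
Likewise, $fD^{1+\beta}g-gD^{1+\beta}f=\mu^\beta\partial_xL(f,g)$.
\end{lem}
\begin{proof}
Use $m(\xi)-m(-\eta)=(\xi+\eta)\int_0^1m'(\tau\xi-(1-\tau)\eta)\,d\tau$ with $m=\xi|\xi|^\beta$ and $m=|\xi|^{1+\beta}$.
\end{proof}

\begin{lem}[Interaction inequality]\label{int}
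Suppose $\partial_t\rho_i+\partial_xj_i=\partial_x\F_i+\RR_i$ for $i=1,2$, all functions being regular and integrable in $x$. With $m_i=\|\rho_i\|_{L^\infty_tL^1_x}$,
\[
\Big|\iint j_1\rho_2-\rho_1j_2\,dx\,dt\Big|\leq2m_1m_2+m_2\|\RR_1\|_1+m_1\|\RR_2\|_1+\|\F_1\rho_2\|_1+\|\F_2\rho_1\|_1 .
\]
\end{lem}
\begin{proof}
Differentiate $\iint_{x>x'}\rho_1(t,x)\rho_2(t,x')\,dx\,dx'$ in time.
\end{proof}

We also use the Gagliardo-Nirenberg inequality for $|z|^2$, in the form
\begin{equation}\label{GN}
\|z\|_8^8\lesssim\|z\|_{L^\infty_tL^2_x}^4\|\partial_x|z|^2\|_2^2 .
\end{equation}
If $\varpi''\sim1$, van der Corput's lemma gives $\|e^{-itP_\varpi}\|_{L^1\to L^\infty}\lesssim|t|^{-1/2}$, and hence the Strichartz estimates of the Schr\"odinger equation. They also hold for $V_\alpha(t)$ on any compact set of nonzero frequencies.

A \emph{smooth solution} is one in $C(I;H^m)$ for all $m$. By the energy method \cite{ABFS}, \eqref{eq} is locally well-posed in $H^s$ for $s>3/2$, and a smooth solution continues as long as its $H^2$ norm stays bounded. In Sections \ref{s3} and \ref{s4}, $u$ is a smooth solution on $I=[0,T]$, and no constant depends on $T$.

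\section{Bilinear estimates}\label{s3}
Let $\delta\leq(10p)^{-2}$ be a dyadic constant, to be fixed in Section \ref{s33}. Put $\Lambda=D^{\frac\alpha2-1}\partial_x$ and
\[
v=u_{\leq\delta},\qquad \mathfrak e=\frac12(\Lambda v)^2+\frac{v^{p+1}}{p+1},\qquad Q=\sum_{\delta\leq\mu\leq1}\sup_y\|\partial_x(z_1\bar z_\mu^y)\|_2^2 .
\]
We measure the frequency $1$ against the energy or against the mass of the low frequencies:
\[
Y_1=Q+\sup_y\iint|z_1|^2\mathfrak e^y,\qquad \B_1=Q+\sup_y\|z_1v^y\|_2^2 .
\]
At other frequencies we set $Y_\lambda[u]=Y_1[u^{(\lambda)}]$ and $\B_\lambda[u]=\lambda^{-4s_c}\B_1[u^{(\lambda)}]$. Finally, let
\begin{gather*}
\Y_\lambda=\sum_{\mu\geq\delta^5\lambda}(\lambda/\mu)^{2s_c}Y_\mu,\qquad \B=\sup_\lambda\B_\lambda,\qquad \N=\|u\|_{k+4}^{k+4},\\
a_\lambda(t)=\lambda^{2s_c}\|u_\lambda(t)\|_{L^2_x}^2,\qquad \E_\lambda(t)=\lambda^{-\sigma}E[u_{\leq\lambda}(t)].
\end{gather*}
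All these quantities are finite. Passing from $u$ to $u^{(\lambda)}$ multiplies $M^2$, $\B$ and $\N$ by $\lambda^{4s_c}$, and turns $\Y_\lambda,a_\lambda,\E_\lambda$ into $\Y_1,a_1,\E_1$. Our smallness hypothesis is
\begin{equation}\tag{$H_\lambda$}
\E_\mu(t)\leq\eps^{k+2}\qquad\text{for all }\mu\geq\lambda,\ t\in I .
\end{equation}
It implies $\|u_{\leq\mu}\|_\infty\lesssim\eps\mu^{\alpha/k}$ and $a_\mu+\E_\mu\lesssim\eps^{k+2}$ for $\mu\gtrsim\lambda$. We always take $\eps$ small in terms of $\alpha,k$ and $\delta$.

\begin{prop}\label{high}
If $(H_\lambda)$ holds, then for $t\in I$
\begin{gather}
|a_\lambda(t)-a_\lambda(0)|+|\E_{\delta\lambda}(t)-\E_{\delta\lambda}(0)|\lesssim\Y_\lambda,\label{almost}\\
Y_\lambda\lesssim\eps\big(a_\lambda(0)+\Y_\lambda\big).\label{rec}
\end{gather}
\end{prop}

\subsection{Local conservation laws}
With $F=v^p-P_{\leq\delta}(u^p)$ we have $v_t+\partial_x(D^\alpha v+v^p)=F_x$. Consider the pairs of densities and currents $(\rho,j)$, $(e,\kappa)$ and $(\mathfrak e,\mathfrak k)$, where
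\begin{equation}\label{dens}
\begin{gathered}
\rho=v^2,\qquad j=J_\alpha(v,v)+\frac{2p}{p+1}v^{p+1},\qquad e=\frac12vD^\alpha v+\frac{v^{p+1}}{p+1},\\
\kappa=\frac14(D^\alpha v)^2+\frac14J_{2\alpha}(v,v)+\frac12v^pD^\alpha v+\frac12J_\alpha(v,v^p)+\frac12v^{2p},\\
\mathfrak k=\frac12J_\alpha(\Lambda v,\Lambda v)+L(\Lambda v,v^p)+\frac12v^{2p}.
\end{gathered}
\end{equation}
The form $L$ in $\mathfrak k$ is given by Lemma \ref{cur} through $\partial_xL(h,g)=gD^{1+\frac\alpha2}h-hD^{1+\frac\alpha2}g$. The \emph{defect} of a pair $(\rho,j)$ is $\partial_t\rho+\partial_xj$. A direct computation with Lemma \ref{cur} gives the defects
\begin{equation}\label{def}
\partial_x(2vF)-2Fv_x\qquad\text{and}\qquad \partial_x\big(L(v,F)+v^pF\big)-F\,\partial_x(D^\alpha v+v^p),
\end{equation}
for the first pair and for the other two, respectively. Let $\Pi=P_{\leq\delta^4}$. We call \emph{admissible} the images of these three pairs under $\Pi$, and also the pairs
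\begin{equation}\label{fourth}
\big(z_\mu^a\bar z_\mu^b,\ J_\alpha(z_\mu^a,\bar z_\mu^b)\big),\qquad\delta\leq\mu\leq1,\quad a,b\in\R .
\end{equation}
For \eqref{fourth}, all bounds on the defect carry a factor $\av{a-b}^C$. We omit it, because these pairs will only be used with $a=b$ or integrated against Schwartz functions of $(a,b)$.

Put
\[
w=u_{\leq\delta^4},\qquad U=u_{\leq2/\delta},\qquad H=\Lambda u_{\leq2},\qquad G=P_{\leq2}(u^p-U^p).
\]
Then $U$ is the sum of the \emph{blocks} $w$, $z_\mu$ and $\bar z_\mu$, with $\delta^4<\mu\leq2/\delta$. A block other than $w$ is \emph{oscillating}, and it is \emph{fast} if $\mu\geq\delta^3$.

\begin{lem}\label{struct}
The defect of an admissible pair equals $\partial_x\F+\RR$, where, up to translations of the factors, $\F$ is a superposition of
\begin{itemize}
\item[(F1)] products of $k+2$ or $2k+2$ blocks, at least two of them fast;
\item[(F2)] $vG$ and $v^pG$;
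\end{itemize}
and $\RR$ is a superposition of
\begin{itemize}
\item[(R1)] products of a factor $\Xi$ with $k$ or $2k$ blocks, at least one of them oscillating. Here $\Xi$ is either $\partial_x(z_\mu\bar z_\nu^y)$, for blocks $z_\mu$ and $\bar z_\nu$, or $zw_x^y$ with $z$ fast;
\item[(R2)] $HG$ and $v^kHG$.
\end{itemize}
\end{lem}
\begin{proof}
Insert $P_{\leq2}(u^p)=P_{\leq2}(U^p)+G$ in the defect. The functions $v_x$, $D^\alpha v_x$ and $z_\mu$, $\delta\leq\mu\leq1$, are of the form $L(H)$, so the terms containing $G$ are of type (F2) or (R2). The other terms are forms of degree $k+2$ or $2k+2$ in $U$, in which $F$ is replaced by $F_0=v^p-P_{\leq\delta}(U^p)$.

Their symbols vanish unless two input frequencies exceed $2\delta^3$ in modulus. Indeed, for \eqref{fourth} one input has size at least $\delta/2$ and another at least $\delta/(2p)$. The symbol of $F_0$ vanishes unless one input exceeds $\delta/p$, and then $\Pi$ forces a second input to exceed $2\delta^3$. Hence only products with two fast blocks contribute when $U$ is expanded. This settles the terms under $\partial_x$ in \eqref{def}, and also $\Pi(F_0D^\alpha w_x)$.

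There remain $\Pi(F_0v_x)$, $\Pi(F_0\partial_xv^p)$, $\Pi(F_0D^\alpha\partial_x(v-w))$ and the defect of \eqref{fourth}. Their symbols are smooth, and odd on the hyperplane $\Sigma:=\sum\xi_i=0$. For \eqref{fourth}, the symbol on this hyperplane is
\[
i\xi\,\big(\varphi(\xi/\mu)-\varphi(2\xi/\mu)\big)^2e^{i(a-b)|\xi|},
\]
where $\xi$ is the frequency of the factor outside $U^p$. Let $q$ be the symmetrized symbol. Fix a product with $n_+$ blocks $z_\mu$ and $n_-$ blocks $\bar z_\mu$. Multiply $q$ by smooth cutoffs, equal to one on the spectra of the blocks, so that it has compact support, on which the frequency of each oscillating block has a fixed strict sign. Consider the following linear forms:
\begin{itemize}
\item $\Sigma$;
\item the frequency $\xi_l$ of each factor $w$;
\item $\xi_i+\xi_j$, for each pair of oscillating factors of opposite signs.
\end{itemize}
Let $\xi$ be a common zero of these forms in the support. Then $n_+n_-\neq0$, and $\xi$ has $n_+$ entries $\tau>0$, $n_-$ entries $-\tau$, and all other entries zero. Since $\Sigma=0$, we get $n_+=n_-$. Thus $-\xi$ is a permutation of $\xi$, and $q(\xi)=0$ by oddness.

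By Taylor's formula, the symbol is therefore a combination of the linear forms with $C_c^\infty$ coefficients. The form $\Sigma$ gives the derivative of a term (F1), and $\xi_l$ gives a term (R1). The form $\xi_i+\xi_j$ gives a term (R1) if $n_++n_-\geq3$. If $n_++n_-=2$, we replace it by $\Sigma-\sum\xi_l$. Only finitely many derivatives of $q$ are used, which accounts for the factor $\av{a-b}^C$ after a translation making $b=0$.
\end{proof}

Let $\mathsf r$ and $\mathsf f$ be the best bounds for $\|\RR\|_1$ and $\sup_y\|(u_{\leq2}^y)^2\F\|_1$ over all admissible pairs, with the above convention for \eqref{fourth}.

\begin{lem}\label{bounds}
\textup{(a)} If $(H_1)$ holds, then $\mathsf r+\mathsf f\lesssim\Y_1$ and $\sup_y\|(H^y)^2\F\|_1\lesssim\eps\Y_1$.

\textup{(b)} If $A\geq2$ and $\|u_{\leq\mu}\|_\infty\lesssim A\mu^{\alpha/k}$ for all $\mu\geq1$, then
\[
\mathsf r\leq A^C(\B\N)^{1/2},\qquad \mathsf f\leq A^C\|u_{\leq2}\|_{k+4}^2\|u\|_{k+4}^{k+2}.
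\]
\end{lem}
\begin{proof}
All estimates below are uniform in translations of the factors, which we omit.

(a) By \eqref{GN}, $\|z_\mu\|_8^8\lesssim\eps^{2k+4}\Y_1$ for $\delta^5\leq\mu\leq2/\delta$. Let $z$ be an oscillating block of frequency $\mu$, and let $f$ be a block or $u_{\leq2}$. Then $f$ is a sum of a term $L(u_{\leq\delta\mu})$ and $O(1)$ terms $z_\nu,\bar z_\nu$ with $\nu\geq\delta\mu$. The definition of $Y_\mu$, the $L^8$ bound and $k\geq4$ give
\begin{equation}\label{zf}
\iint|z|^2|f|^{2k-2}\lesssim\iint|z|^2|f|^{k+2}\lesssim\Y_1 .
\end{equation}
The definition of $Y_\mu$ also gives $\|z\Lambda w\|_2^2\lesssim\Y_1$ for fast $z$, and $\|\Xi\|_2^2\lesssim\Y_1$. For the latter we use $w_x=L(\Lambda w)$, and $z_\nu=L(\Lambda u_{\leq\delta\mu})$ for blocks with $\nu<\delta\mu$. By H\"older's inequality, the contributions of (R1) to $\mathsf r$ and of (F1) to $\mathsf f$ are $O(\Y_1)$.

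Next, $H$ is $\Lambda w$ plus $O(1)$ terms $L(u_\nu)$, and for fast $z$
\begin{gather*}
\iint|\Lambda w|^2|z|^2|f|^k\lesssim\eps^k\Y_1,\\
\iint|z_\nu|^2|z|^2|f|^k\leq\Big(\iint|z|^2|z_\nu|^{k+2}\Big)^{\frac2{k+2}}\Big(\iint|z|^2|f|^{k+2}\Big)^{\frac k{k+2}}\lesssim\eps^4\Y_1 .
\end{gather*}
This proves the last claim for (F1).

Now write $G=\sum_{\mu>2/\delta}P_{\leq2}(u_{\leq\mu}^p-u_{\leq\mu/2}^p)$. Since $P_{\leq2}(u_\mu u_{\leq\delta\mu}^k)=0$, each summand consists of $O(1)$ terms
\begin{equation}\label{Gmu}
L(u_\mu,u_{\mu'},f_1,\dots,f_{k-1}),\qquad\delta\mu<\mu'\leq\mu,\quad f_i\in\{u_{\leq\mu},u_{\leq\mu/2},u_{\leq\delta\mu}\}.
\end{equation}
Rescale $\mu$ to $1$. In $HG$, place $Hu_\mu$ in $L^2$, which is possible since $2\leq\delta\mu$, and estimate the other factors as in \eqref{zf}. The argument for \eqref{zf} also bounds $u_{\leq2}^3G$. Scaling back, we find
\[
\|HG\|_1+\|u_{\leq2}^3G\|_1\lesssim\sum_{\mu>2/\delta}\big(\mu^{\frac\alpha2-1-2s_c}+\mu^{-4s_c}\big)\sum_{\delta^2\mu\leq\nu\leq\mu}Y_\nu\lesssim\Y_1 .
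\]
As $\|H\|_\infty+\|v\|_\infty\lesssim\eps$, this handles (F2) and (R2).

(b) The bound for $\mathsf f$ is H\"older's inequality. For (R1), use $\|\Xi\|_2^2\lesssim\B$ and $\|f^k\|_2^2\lesssim A^{k-4}\N$ for each block $f$. Finally, \eqref{Gmu} gives
\[
\|HG\|_1\lesssim\sum_{\mu>2/\delta}\mu^{-\frac\alpha2}\B^{\frac12}(A\mu^{\frac\alpha k})^{\frac{k-4}2}\N^{\frac12}\leq A^C(\B\N)^{\frac12}.\qedhere
\]
\end{proof}

\subsection{Interaction estimates}\label{s33}
Set $\Z_1=M^2+M\mathsf r+\mathsf f$ and $\Z_\lambda[u]=\lambda^{-4s_c}\Z_1[u^{(\lambda)}]$. Along with Proposition \ref{high} we prove that, without any smallness hypothesis,
\begin{equation}\label{BZ}
\B_\lambda\lesssim\Z_\lambda+\|u_{\leq2\lambda}\|_{k+4}^{k+4}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{high} and \eqref{BZ}]
By scaling, let $\lambda=1$. Integrating the conservation laws for $|z_1|^2$ and $\Pi\mathfrak e$ gives \eqref{almost}.

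We shall apply Lemma \ref{int} with $\rho_1=z_1^a\bar z_1^b$ and with $\rho_2$ a translate of an admissible density. If $\rho_2$ comes from \eqref{fourth} or from $\Pi\rho$, the right-hand side is $O(\Z_1)$. If $(H_1)$ holds and $\rho_2$ comes from \eqref{fourth} or from $\Pi\mathfrak e$, it is $O(\eps(a_1(0)+\Y_1))$. The latter follows from Lemma \ref{bounds}(a), because $m_1\lesssim\min(\eps,a_1(0)+\Y_1)$, $m_2\lesssim\eps$, $z_\mu=L(H)$ and $\mathfrak e\lesssim|L(H)|^2+\eps v^2$. It remains to recover $Y_1$ and $\B_1$ from the left-hand sides.

\underline{Step 1}: \emph{Comparable frequencies.} Let $f=z_1$, $g=z_\mu^y$, $\rho_1=f^{a_1}\bar f^{a_2}$ and $\rho_2=g^{a_3}\bar g^{a_4}$. Denote the four frequencies by $\xi_1,-\xi_2,\xi_3,-\xi_4$, with $\xi_i>0$. The current $J_\alpha(f,\bar f)$ has symbol $\mathsf c(\xi_1,\xi_2)=(\omega(\xi_1)-\omega(\xi_2))/(\xi_1-\xi_2)$. When $\xi_1-\xi_2+\xi_3-\xi_4=0$ we have $\mathsf c(\xi_1,\xi_2)-\mathsf c(\xi_3,\xi_4)=(\xi_1-\xi_4)\,\mathsf d(\xi)$, where
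\[
\mathsf d(\xi)=\int_0^1\!\!\int_0^1\omega''\big(\tau\tau'\xi_1+(1-\tau)\tau'\xi_2+(1-\tau)(1-\tau')\xi_3+\tau(1-\tau')\xi_4\big)\,d\tau\,d\tau'
\]
is smooth and positive. Integrate $\iint j_1\rho_2-\rho_1j_2$ against the Schwartz function of $(a_1,\dots,a_4)$ that produces the multiplier $(\xi_1-\xi_4)/\mathsf d(\xi)$ on the relevant compact set. The resulting form has symbol $(\xi_1-\xi_4)^2$, so it equals $\|\partial_x(f\bar g)\|_2^2$. This gives both bounds for $Q$.

\underline{Step 2}: \emph{Separated frequencies.} Integrating $z_1^a\bar z_1^b$ so as to produce the multiplier $1/\mathsf c$, we obtain a density $\rho_1=L(z_1,\bar z_1)$ with current $j_1=|z_1|^2$. Fix an even Schwartz function $\pi\geq0$ with $\int\pi=1$ and spectrum in $[-\delta^4,\delta^4]$. Take $\rho_2=\pi*\mathfrak e^y=\pi*\Pi\mathfrak e^y$, and let $\mathsf T=\sup_y\iint|z_1|^2\,\pi*\mathfrak e^y$. By \eqref{dens}, Lemma \ref{cur} and $\|v\|_\infty\lesssim\eps$,
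\[
\iint|\rho_1j_2|\leq(C_0\delta^\alpha+C\eps)\mathsf T,
\]
where $C_0$ does not depend on $\delta$. We now fix $\delta$ with $C_0\delta^\alpha\leq\frac14$. For small $\eps$ this term is absorbed, and $\mathsf T\lesssim\eps(a_1(0)+\Y_1)$. Since $z_1$ has bounded frequencies,
\[
|z_1|^2\lesssim\av\cdot^{-2}*|z_1|^2\lesssim\pi*\av\cdot^{-2}*|z_1|^2 .
\]
Hence $\iint|z_1|^2\mathfrak e^y\lesssim\mathsf T$, which proves \eqref{rec}. The same argument with $\rho$ in place of $\mathfrak e$ proves \eqref{BZ}. In that case the term $v^{p+1}$ in $j$ is not absorbed, and contributes $O(\|u_{\leq2}\|_{k+4}^{k+4})$.
\end{proof}

The next consequence of the definition of $\B_\mu$ does not use the equation.

\begin{lem}\label{wr}
For $\beta\in\{\alpha,2\}$ and $f=u_{\leq\lambda}$, we have $\sup_y\|f^yD^\beta f-fD^\beta f^y\|_2^2\lesssim\lambda^{2\beta-\alpha}\sup_{\mu\leq\lambda}\B_\mu$.
\end{lem}
\begin{proof}
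Write $f\otimes f=\sum_{\mu\leq\lambda}(u_\mu\otimes u_{\leq\mu}+u_{\leq\mu/2}\otimes u_\mu)$. It suffices to bound the contribution of each summand in $L^2$ by $C\mu^{\beta-\alpha/2}\sup_{\nu\le\mu}\B_\nu^{1/2}$, and we may take $\mu=1$. The bound is immediate for $u_1\otimes u_{\leq\delta}$. For the other pieces, the symbol $|\xi|^\beta-|\eta|^\beta$ is a smooth multiple of $|\xi|-|\eta|$. So we only need to bound $(g\bar h)_x$ and $g_xh-gh_x$, where $g,h$ are translates of $z_1,z_\nu$ and $\delta<\nu\leq1$. The first is controlled by $Q$, and for the second we use
\[
|g_xh-gh_x|^2=|(g\bar h)_x|^2-(|g|^2)_x(|h|^2)_x.\qedhere
\]
\end{proof}

\section{Monotonicity formula}\label{s4}
The goal of this section is the following a priori estimate.

\begin{prop}\label{mor}
Let $A\geq2$. Suppose that $(H_1)$ holds, that $Y_\mu\leq1$ for $\mu\geq\delta^5$, and that $\|u_0\|_{L^2}\leq A$. Then $\B+\N\leq A^C$.
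\end{prop}

We assume these hypotheses throughout the section. Put $\gamma=(k-2\alpha)/(k+4)\leq2s_c$. By \eqref{range}, $\gamma>\max(0,1-\alpha)$. We may therefore fix $\theta\in(\frac12,1)$ with $\theta\leq\alpha$ and $\theta(1+\gamma/\alpha)>1$.

\subsection{Low frequencies}
\begin{lem}\label{low}
We have $\Z_1\leq A^C$ and $\B\leq A^C(1+\N)$. For $\lambda\leq1$,
\begin{equation}\label{loweq}
\|u_{\leq2\lambda}\|_{k+4}^2\|u\|_{k+4}^{k+2}\leq A^C\lambda^\gamma(1+\N),\qquad \Z_\lambda+\B_\lambda\leq A^C(1+\lambda^\gamma\N).
\end{equation}
\end{lem}
\begin{proof}
For $\lambda\geq1$, Lemma \ref{bounds}(a) gives $\Z_\lambda\leq A^C$. By $(H_1)$ and Bernstein's inequality, $\|u_{\leq\mu}\|_\infty\lesssim A\mu^{\alpha/k}$ for all $\mu$. So for $\lambda\leq1$, Lemma \ref{bounds}(b) applied to $u^{(\lambda)}$ gives
\begin{equation}\label{Zl}
\Z_\lambda\leq A^C\big(1+\lambda^{2s_c}(\B\N)^{1/2}+\|u_{\leq2\lambda}\|_{k+4}^2\|u\|_{k+4}^{k+2}\big).
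\end{equation}
By \eqref{BZ}, $\B\leq A^C(1+(\B\N)^{1/2}+\N)$, whence $\B\leq A^C(1+\N)$. Next, \eqref{GN} and Bernstein's inequality give
\begin{equation}\label{L8}
\|u_\mu\|_q^q\lesssim A^{q-4}\mu^{2-\alpha+\frac{q-8}2}\B,\qquad q\geq8 .
\end{equation}
For $q=k+4$ the power of $\mu$ is $(k-2\alpha)/2$. Summing in $\mu$ gives the first bound in \eqref{loweq}. The second follows from \eqref{Zl} and \eqref{BZ}.
\end{proof}

\subsection{The localized formula}
We use a slowly decaying weight, as in \cite{KMR}. Let $W=\pi*\av\cdot^{-3/2}$, so that $W\sim\av x^{-3/2}$ and $|W^{(i)}|\lesssim\av x^{-3/2-i}$. For $R\geq1$ put $W_\ell(x)=W((x-\ell)/R)$, $\av f_\ell=\int W_\ell f\,dx$ and $\phi(x)=(W*W)(x/R)$. Define
\[
\br fg=\iint\phi(x-y)f(x)g(y)\,dx\,dy=\int\av f_\ell\av g_\ell\,\frac{d\ell}R .
\]
We have $\phi\sim\av{x/R}^{-3/2}$ and $|\phi''|\lesssim R^{-2}\phi$. Moreover $\widehat\phi\geq0$, and $\widehat\phi$ is supported in $[-\delta^4/R,\delta^4/R]$. Since $\alpha,\theta\geq\frac12$,
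\begin{equation}\label{W}
|D^\alpha W_\ell|\lesssim R^{-\alpha}W_\ell,\qquad\int\frac{|W_\ell(x+y)-W_\ell(x)|}{|y|^{1+\theta}}\,dy\lesssim R^{-\theta}W_\ell(x).
\end{equation}
To see this, take $R=1$, $\ell=0$, and split the singular integrals at $|y|=\av x/2$.

For a real function $f$ with bounded spectrum, let $\D(f)=\br\rho\kappa-\br je$, where the densities \eqref{dens} are computed from $f$. Apply Lemma \ref{int} to $\Pi e^y$ and $\Pi\rho$, and integrate against $\phi(y)$. The projections $\Pi$ disappear because of the support of $\widehat\phi$. After rescaling we obtain
\begin{equation}\label{Dint}
\Big|\int_I\D(u_{\leq\delta\lambda})\,dt\Big|\leq A^CR\lambda^\alpha\Z_\lambda,\qquad R^{-1}\leq\lambda\leq1 .
\end{equation}
The quartic part of $\D$ is $\frac{\alpha+1}2\V+\Q$, where
\begin{gather*}
\V(f)=\br{f^2}{(D^\alpha f)^2}-\br{fD^\alpha f}{fD^\alpha f}=\frac12\iint\phi(x-y)\big|(D^\alpha_x-D^\alpha_y)f(x)f(y)\big|^2dx\,dy,\\
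\Q(f)=\br{f^2}{r_\kappa}-\tfrac12\br{r_j}{fD^\alpha f},\\
r_j=J_\alpha(f,f)-(\alpha+1)fD^\alpha f,\qquad r_\kappa=\tfrac14\big(J_{2\alpha}(f,f)-(2\alpha+1)(D^\alpha f)^2\big).
\end{gather*}

\begin{lem}\label{ker}
Let $f,g$ have frequencies in $[-4,4]$, let $\beta\in\{\alpha,2\alpha\}$ and $1<q<\infty$. Then $\av{|D^\alpha f|^2}_\ell\lesssim\av{|f|^2}_\ell$, and
\begin{gather*}
|\av{J_\beta(f,g)-(\beta+1)fD^\beta g}_\ell|\lesssim R^{-\theta}\av{|f|^q+|g|^{q'}}_\ell,\\
|\av{J_{2\alpha}(f,g)-(2\alpha+1)D^\alpha fD^\alpha g}_\ell|\lesssim R^{-\theta}\av{|f|^2+|g|^2}_\ell .
\end{gather*}
\end{lem}
\begin{proof}
The kernel $K$ of $D^\beta P_{\leq4}$ is $O(\av y^{-1-\theta})$. By \eqref{W}, $|K|*W_\ell\lesssim W_\ell$, which gives the first claim. Let $\overline W(x,y)$ be the mean of $W_\ell$ between $x$ and $y$. By Lemma \ref{cur}, the average in the second claim equals
\[
(\beta+1)\iint K(x-y)\big(\overline W(x,y)-W_\ell(x)\big)f(x)g(y)\,dx\,dy .
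\]
By \eqref{W}, the modulus of this kernel has integral $O(R^{-\theta}W_\ell(x))$ in $y$ and $O(R^{-\theta}W_\ell(y))$ in $x$. Now use $|fg|\leq|f|^q+|g|^{q'}$. For the last claim, apply the second with $\beta=2\alpha$ to $(f,g)$, and with $\beta=\alpha$ to $(f,D^\alpha g)$ and $(D^\alpha g,f)$.
\end{proof}

The algebra in the next lemma is that of \cite{Ta} and \cite[Section 6]{CLS2}.

\begin{lem}\label{tao}
There are $c_0>0$ and $\nu_1\sim R^{-\theta/\alpha}$ such that, at each time and for all $\nu\geq1/R$,
\[
\D(v)\geq\Q(v)+c_0\V(v)+c\nu^\alpha\int v_{>\nu}^2v^{k+2}\,dx-CR^{1-\theta}\|v_{\leq\nu_1}\|_{L^{k+4}_x}^2\|v\|_{L^{k+4}_x}^{k+2}.
\]
\end{lem}
\begin{proof}
Fix $\ell$, and multiply $W_\ell$ by a constant so that $\av{v^2}=1$. Set
\[
m=\av{vD^\alpha v},\quad P=\av{v^{p+1}},\quad S=\av{v^pD^\alpha v},\quad a^2=\av{(D^\alpha v)^2}-m^2,\quad b^2=\av{v^{2p}}-P^2 .
\]
By Lemma \ref{ker}, the integrand in $\ell$ of $\D(v)-\Q(v)$ is
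\begin{equation}\label{alg}
\frac{\alpha+1}2a^2+\frac{b^2}2+\frac{\alpha+2}2S-\Big(1+\frac\alpha{k+2}\Big)mP+\frac{k^2P^2}{2(k+2)^2}+O(R^{-\theta}P).
\end{equation}
The Cauchy-Schwarz inequality for $D^\alpha v-mv$ and $v^p-Pv$ gives $S\geq mP-ab$. The convexity inequality $(p+1)v^pD^\alpha v\geq D^\alpha(v^{p+1})$ of \cite{CC} and \eqref{W} give $S\geq-CR^{-\alpha}P$. Choose $h$ with
\[
1+\frac\alpha{k+2}<h<\sqrt{\alpha+1}\leq\frac{\alpha+2}2 .
\]
Use the first bound on $hS$ and the second on $(\frac{\alpha+2}2-h)S$. Then \eqref{alg} is at least $c_0a^2+c'mP-CR^{-\theta}P$, with $c'>0$.

For $\alpha<2$, the singular integral formula for $D^\alpha$ and the Cauchy-Schwarz inequality give
\[
vD^\alpha v-\tfrac12D^\alpha(v^2)=c\int\frac{(v-v^y)^2}{|y|^{1+\alpha}}\,dy\gtrsim\nu^\alpha v_{>\nu}^2 .
\]
For $\alpha=2$ the left-hand side is $v_x^2$, and $\av{v_x^2}\gtrsim\nu^2\av{v_{>\nu}^2}$ when $R\nu\geq1$. In both cases $m\geq c\nu^\alpha\av{v_{>\nu}^2}-CR^{-\alpha}$. Use this with $\nu$, and with a large multiple $\nu_1$ of $R^{-\theta/\alpha}$. Since $1\leq2\av{v_{>\nu_1}^2}+2\av{v_{\leq\nu_1}^2}$, we find that \eqref{alg} is at least
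\[
c_0a^2+c\nu^\alpha\av{v_{>\nu}^2}P-CR^{-\theta}\av{v_{\leq\nu_1}^2}P .
\]
Undo the normalization and integrate in $\ell$. To conclude, use $\|\phi\|_{L^1}\lesssim R$, and $v_{>\nu}^2\lesssim\phi*v_{>\nu}^2$, which holds because $v$ has bounded frequencies.
\end{proof}

\subsection{The sign of the quartic error}
\begin{lem}\label{quart}
If $R\mu$ is large enough, then for every real $f\in H^2$
\[
\Q(f_{\leq\mu})-\Q(f_{\leq\mu/2})\geq-C(R\mu)^{-\theta}\V(f).
\]
\end{lem}
\begin{proof}
By scaling, let $\mu=1$. Put $\xi_\pm=\xi\pm\zeta/2$ and $\mathcal W(\xi,\zeta)=\widehat f(\xi_+)\overline{\widehat f(\xi_-)}$, which is even in $\xi$. In these variables, $fD^\alpha f$, $r_j$ and $r_\kappa$ have real symbols $s_0$, $s_j$ and $s_\kappa$, even in $\xi$ and in $\zeta$. Up to a positive constant, the left-hand side is
\begin{equation}\label{wig}
\int\widehat\phi(\zeta)\iint\Big(s_\kappa(\xi',\zeta)-\tfrac12s_j(\xi,\zeta)s_0(\xi',\zeta)\Big)\Delta\;\mathcal W(\xi,\zeta)\overline{\mathcal W(\xi',\zeta)}\,d\xi\,d\xi'\,d\zeta,
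\end{equation}
where $\Delta=\Theta_1(\xi)\Theta_1(\xi')-\Theta_{1/2}(\xi)\Theta_{1/2}(\xi')$ and $\Theta_\nu(\xi)=\varphi(\xi_+/\nu)\varphi(\xi_-/\nu)$. Here $|\zeta|\leq1/R$ is small. Split each of $\xi,\xi'$ into a low and a high part with the cutoff $\varphi(32\,\cdot)$. The low-low part vanishes.

\underline{Step 1}: \emph{Low-high part.} If $\xi'$ is low, then $\Delta=\Theta_1(\xi)-\Theta_{1/2}(\xi)$, so each term is a bracket of two quadratic expressions. In the low one we may replace $f$ by $f_2=f_{\leq1/8}$. In the high one we may replace it by a smooth projection $f_1$ of $f$ to $\frac13\leq|\xi|\leq3$. The cutoffs are superpositions of translations with Schwartz weights, and each bracket contains $r_j$ or $r_\kappa$. By Lemma \ref{ker}, this part is $O(R^{-\theta}\br{f_1^2}{f_2^2})$.

Now $f_1(x)f_2(y)$ is obtained from $(D_x^\alpha-D_y^\alpha)f(x)f(y)$ by the multiplier $(|\xi_1|^\alpha-|\xi_2|^\alpha)^{-1}$, cut off to the spectra of $f_1$ and $f_2$. Its kernel is $O(\av{y_1}^{-10}\av{y_2}^{-1-\alpha})$. Since $\av\cdot^{-3/2}*\phi\lesssim\phi$, it is bounded on $L^2(\phi(x-y)\,dx\,dy)$. Thus $\br{f_1^2}{f_2^2}\lesssim\V(f)$. The case where $\xi$ is low is the same.

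\underline{Step 2}: \emph{High-high part.} By evenness we may restrict to $\xi,\xi'\in[\frac1{32},3]$ and symmetrize the symbol in $\xi,\xi'$. On this set $s_j/\zeta^2$ and $s_\kappa/\zeta^2$ are smooth. At $\zeta=0$, Taylor's formula gives
\[
s_0=\xi^\alpha,\qquad\frac{s_j}{\zeta^2}=-\frac{\alpha(\alpha+1)(\alpha-1)}{12}\xi^{\alpha-2},\qquad\frac{s_\kappa}{\zeta^2}=\frac{\alpha(\alpha+1)(2\alpha+1)}{24}\xi^{2\alpha-2}.
\]
Hence, for $\xi'=\xi$ and small $\zeta$,
\[
\zeta^{-2}\big(s_\kappa-\tfrac12s_js_0\big)=\tfrac18\alpha^2(\alpha+1)\xi^{2\alpha-2}+O(\zeta^2)>0 .
\]
Also, for $\xi'=\xi$ we have $\Delta=\psi(\xi_+)^2\varphi(\xi_-)^2+\varphi(2\xi_+)^2\psi(\xi_-)^2$, where $\psi=\varphi\sqrt{1-\varphi(2\,\cdot)^2}$ is smooth. So the symmetrized symbol is $\zeta^2b(\xi,\xi',\zeta)$, with $b(\xi,\xi,\zeta)=b_1(\xi,\zeta)^2+b_2(\xi,\zeta)^2$ for smooth real $b_i$. A smooth symmetric function that vanishes on the diagonal vanishes there to second order. Therefore
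\[
b=\sum_{i=1,2}b_i(\xi,\zeta)b_i(\xi',\zeta)+(\xi-\xi')^2\,\widetilde b,\qquad\widetilde b\text{ smooth}.
\]
The sum contributes $\sum_i\int\widehat\phi\,\zeta^2|\int b_i\mathcal W\,d\xi|^2d\zeta\geq0$ to \eqref{wig}.

For the last term, note that $\xi-\xi'=\xi_+-\xi'_+=\xi_--\xi'_-$. Let $z$ be a smooth projection of $f$ to a large compact interval of positive frequencies, and let $\Psi=(\partial_x+\partial_y)(z(x)\bar z(y))$. The last term is a superposition, with a Schwartz weight, of integrals of $\phi''(x-y)$ against a translate of $\Psi$ times a translate of $\overline\Psi$. Since $(\xi_1-\xi_2)/(\xi_1^\alpha-\xi_2^\alpha)$ is smooth for $\xi_i>0$, we obtain $\Psi$ from $(D_x^\alpha-D_y^\alpha)f(x)f(y)$ by a $C_c^\infty$ multiplier. This term is therefore $O(R^{-2}\V(f))$.
\end{proof}

\subsection{Closure}
\begin{proof}[Proof of Proposition \ref{mor}]
Let $R$ be large and dyadic, let $\lambda=C_*/R\leq\frac12$, and put $v'=u_{\leq\delta\lambda}=v_{\leq\delta\lambda}$. Sum Lemma \ref{quart} for $f=v$ over $\delta\lambda<\mu\leq1$. If the dyadic constant $C_*$ is large enough, we get
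\[
\Q(v)\geq\Q(v')-c_0\V(v).
\]
By H\"older's inequality and $\|v'\|_\infty^k\leq A^C\lambda^\alpha$,
\[
\Q(v')=\D(v')-\tfrac{\alpha+1}2\V(v')+O\big(A^CR\lambda^\alpha\|v'\|_{L^{k+4}_x}^{k+4}\big).
\]
Hence \eqref{Dint}, Lemma \ref{wr} and \eqref{loweq} give $|\int_I\Q(v')\,dt|\leq A^CR\lambda^\alpha(1+\lambda^\gamma\N)$. Also $|\int_I\D(v)\,dt|\leq A^CR$, by \eqref{Dint}. Integrating Lemma \ref{tao} in time and using \eqref{loweq}, we conclude that
\[
\nu^\alpha\iint v_{>\nu}^2v^{k+2}\leq A^C\big(R+(R^{1-\alpha-\gamma}+R^{1-\theta-\theta\gamma/\alpha})\N\big)\leq A^C(R+R^{-c}\N).
\]
By \eqref{GN} and scaling, $\|u_\mu\|_{k+4}^{k+4}\lesssim\mu^{-4s_c}$ for $\mu>\delta$, so $\|u-v\|_{k+4}\lesssim1$. One more use of \eqref{loweq} gives, for $1/R\leq\nu\leq1$,
\[
\N\lesssim1+\iint(v_{>\nu}^2+v_{\leq\nu}^2)v^{k+2}\leq A^C\big(\nu^{-\alpha}R+(\nu^{-\alpha}R^{-c}+\nu^\gamma)\N\big).
\]
Choose first $\nu^{-1}$ and then $R$ comparable to large powers of $A$. We obtain $\N\leq A^C$, and Lemma \ref{low} then bounds $\B$.
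\end{proof}

\section{Global bounds and scattering}\label{s5}
\begin{prop}\label{boot}
There are $c_1,C_1>0$ such that the following holds. Let $\eps$ be small, let $\eps$ and $N$ be dyadic with $\eps^{-1}\leq N\leq\exp(c_1\log^2\eps)$, and put $\eta=\eps^{k+5}$. If $u$ is a smooth solution on $[0,T]$ with $\|u_0\|_{L^2}\leq N$ and $\sup_{\lambda\geq N}\E_\lambda(0)\leq\eta$, then
\[
\sup_{t,\ \lambda\geq N}\E_\lambda(t)\leq\tfrac32\eta,\qquad\sup_{\lambda\geq\delta^5N}Y_\lambda\leq\eta,\qquad\B+\N\leq N^{C_1}.
\]
\end{prop}
\begin{proof}
By continuity in $T$, we may assume $\sup_{t,\lambda\geq N}\E_\lambda\leq2\eta$ and $\B+\N\leq2N^{C_1}$. For $\lambda\leq N$ we have $\E_\lambda\lesssim(N/\lambda)^2\E_N$, so $(H_{\eps N})$ holds. Put $X_\lambda=\sup_{\mu\geq\lambda}Y_\mu$. By \eqref{rec} and $a_\mu\lesssim\E_{2\mu}$,
\begin{equation}\label{X}
X_\lambda\leq C\eps\eta(N/\lambda)^2+C\eps X_{\delta^5\lambda},\qquad\eps N\leq\lambda\leq N .
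\end{equation}
For $\mu\leq N$ we have $Y_\mu\lesssim\mu^{4s_c}(\B+\N)\lesssim N^{C_1+2}$. Thus \eqref{X} with $\lambda=\eps N$ gives $X_{\eps N}\lesssim N^{C_1+2}$. Starting from $\lambda=\delta^5N$, we can iterate \eqref{X} at least $c\log(1/\eps)$ times. This yields
\[
X_{\delta^5N}\lesssim\eps\eta+e^{-c\log^2\eps}N^{C_1+2}\lesssim\eps\eta,
\]
if $c_1$ is small in terms of $C_1$. By \eqref{almost}, $\E_\lambda(t)\leq\eta+C\eps\eta\leq\frac32\eta$ for $\lambda\geq N$. Finally, Proposition \ref{mor} applies to $u^{(N)}$ with $A=N^2$. It gives $\B+\N\leq N^C$ with $C=C(\alpha,k)$, and we take this exponent as $C_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
By the symmetry $(t,x)\mapsto(-t,-x)$, it suffices to consider $t\geq0$.

\underline{Step 1}: \emph{Smooth data.} Let $\tau=e^{-\Gamma\sqrt{\log N_0}}$, and let $\eps$ be the least dyadic number with $\eps^{k+5}\geq\tau$. Split $u_0$ at frequency $N_0$. By \eqref{tail} and the Bernstein and Sobolev inequalities, $\E_\lambda(0)\lesssim\lambda^{-\sigma}N_0^{2k}+\tau^2$. If $\Gamma$ is large, this is at most $\eps^{k+5}$ for $\lambda\geq N$, with a dyadic $N\sim(N_0/\eps)^C$. Moreover
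\[
\log N\lesssim\Gamma^{-2}\log^2\eps+\log(1/\eps).
\]
So Proposition \ref{boot} applies once $\Gamma$ is large, and then $N\leq N_0^C$.

Let $m_\lambda>0$ satisfy $m_\lambda\leq m_{2\lambda}\leq2^{2s+5}m_\lambda$. Then $\sum_{\lambda\geq N}m_\lambda\Y_\lambda\lesssim m_N+\sum_{\lambda\geq N}m_\lambda Y_\lambda$. For $\Gamma$ large in terms of $s$, \eqref{rec} and \eqref{almost} give
\begin{equation}\label{env}
\sum_{\lambda\geq N}m_\lambda\sup_ta_\lambda(t)\lesssim m_N+\sum_{\lambda\geq N}m_\lambda a_\lambda(0).
\end{equation}
With $m_\lambda=\lambda^4$ this bounds the $H^2$ norm, so $u$ is global. With $m_\lambda=\lambda^{2(s-s_c)}$ it gives the stated $H^s$ bound. The conservation law for $\Pi\rho$ and Lemma \ref{bounds}(b), applied to $u^{(\lambda)}$, give
\begin{equation}\label{lowmass}
\sup_t\|u_{\leq\delta\lambda}(t)\|_{L^2_x}^2\leq\|P_{\leq\delta\lambda}u_0\|_{L^2}^2+N^C\lambda^{2s_c}.
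\end{equation}
By \eqref{GN} and scaling, $\|u_\mu\|_q^q\lesssim\mu^{q\alpha/k-\alpha-2}$ for $\mu\geq N$ and $q\geq8$. Together with \eqref{L8}, this shows that
\begin{equation}\label{Lq}
\|u\|_q\lesssim_qN^C,\qquad8<q<2k .
\end{equation}

\underline{Step 2}: \emph{General data.} The data $P_{\leq2^n}u_0$ satisfy \eqref{tail}. Let $u^n$ be the corresponding smooth solutions. Choose $m_\lambda$ as above, with $m_\lambda\lambda^{-2(s-s_c)}\to\infty$ and with the right-hand side of \eqref{env} finite for $u_0$. By \eqref{env} and \eqref{lowmass},
\begin{equation}\label{tight}
\lim_{\lambda\to\infty}\sup_{n,t}\big(\|u^n_{>\lambda}(t)\|_{H^s}+\|u^n_{\leq1/\lambda}(t)\|_{H^s}\big)=0 .
\end{equation}
The functions $(u^n)^p$ are bounded in $L^{q}_{t,x}$ with $q=(k+4)/p\in(1,2)$. By the equation and the Arzel\`a-Ascoli theorem, a subsequence converges in $C_{\rm loc}(\R_+;L^2_{\rm loc})$ to a distributional solution $u$. By lower semicontinuity, $u$ inherits \eqref{Lq}, \eqref{tight} and the bounds on the $H^s$ norm, on $\B$ and on $\N$. Bernstein's inequality gives $\partial_xP_{\leq\lambda}(u^p)\in L^q_tL^2_x$, so $u_{\leq\lambda}$ is continuous in $H^s$. By \eqref{tight}, so is $u$.

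If $\alpha\geq1$ or $s>3/2$, continuous dependence and persistence of regularity \cite{Ve,KK,CLS1,ABFS} show that $u$ agrees with the local solution on its lifespan. This lifespan is infinite, since $u\in C(\R_+;H^s)$.

\underline{Step 3}: \emph{Scattering.} By \eqref{tight}, it suffices to show that $V_\alpha(-t)u_\lambda(t)$ converges in $L^2$ for each $\lambda$. If $k\geq6$, then $8<6p/5<2k$, so $u^p\in L^{6/5}_{t,x}$ by \eqref{Lq}. The convergence follows from Duhamel's formula and the Strichartz estimates. For $k=4$ it is Proposition \ref{quint} below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $\|P_{>N_0}u_0\|_{\dot H^{s_c}}\leq N_0^{s_c-s}\|u_0\|_{H^s}$. So \eqref{tail} holds with $N_0=C(1+\|u_0\|_{H^s})^C$.
\end{proof}

\section{The quintic case}\label{s6}
Let $k=4$, and let $u$ be the solution constructed above. We use only that $u\in C_tL^2_x\cap L^\infty_tL^2_x\cap L^8_{t,x}$ and $\B<\infty$ on $\R_+\times\R$. Constants may now depend on $u$ and on the frequency $\xi_0$ fixed below.

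\begin{prop}\label{quint}
For each $\lambda$, $V_\alpha(-t)u_\lambda(t)$ converges in $L^2$ as $t\to\infty$.
\end{prop}

\subsection{A perturbed Schr\"odinger equation}
For real $\varpi\in C^2(\R)$ with $|\varpi''-2|\leq1$, consider
\begin{equation}\label{NLS}
i\partial_tw=P_\varpi w+|w|^4w .
\end{equation}
The Strichartz estimates and the local theory in $L^2$ are uniform in $\varpi$. So is the usual stability property: if two functions in $L^6_{t,x}$ satisfy the same Duhamel equation up to an error that is small in $L^6$ in terms of $A$, and one has norm at most $A$, then the other has norm at most $A+1$. This follows from the $L^{6/5}\to L^6$ estimate by subdividing the time interval. Dodson's theorem \cite{DoS} states that, for $\varpi=\xi^2$, every solution with data in $L^2$ is global and belongs to $L^6(\R^2)$.

\begin{lem}\label{nls}
For every $M$ there are $\beta(M)>0$ and $C(M)$ such that, if $|\varpi''-2|\leq\beta(M)$, all solutions of \eqref{NLS} with mass at most $M$ are global and satisfy $\|w\|_6\leq C(M)$.
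\end{lem}
\begin{proof}
We argue by induction on the mass, with a refined Strichartz inequality in the manner of \cite{Bo,KPV}. The claim holds for small $M$. Suppose that the supremum $M_c$ of the masses for which it holds is finite. Then there are $\varpi_n$ with $\varpi_n''\to2$ uniformly, and solutions $w_n$ with $\limsup M[w_n]\leq M_c$ and $\|w_n\|_6\to\infty$. Write $V_n=e^{-itP_{\varpi_n}}$. Translations, scaling and Galilean transformations preserve this setting, and allow us to assume $\varpi_n(0)=\varpi_n'(0)=0$. Then $\varpi_n\to\xi^2$ locally uniformly. We need two facts.

(i) For fixed $f\in L^2$ and $F\in L^{6/5}_{t,x}$, the functions $V_nf$ and the Duhamel integrals of $F$ converge in $L^6_{t,x}$ to those for $\varpi=\xi^2$. By density it suffices to take $\widehat f$, and the spatial Fourier transform of $F$, in $C_c^\infty$. Then we have convergence in $L^6_x$ at each time, and the uniform bound $C\av t^{-1/3}$.

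(ii) If solutions $b_n$ are bounded in $L^6(J_n\times\R)$, $0\in J_n$, and $b_n(0)\rightharpoonup0$ in $L^2$, then $1_{J_n}b_n\to0$ in $L^5_{\rm loc}$. Indeed, $|b_n|^4b_n$ is bounded in $L^1_tL^2_x$ by the Strichartz estimates, and $\|D^{1/2}V_nf\|_{L^\infty_xL^2_t}\lesssim\|f\|_{L^2}$ because $|\varpi_n'(\xi)|\sim|\xi|$. So the high frequencies of $b_n$ are uniformly small in $L^2_{\rm loc}$, while the low ones are equicontinuous. Hence $1_{J_n}b_n$ is precompact in $L^2_{\rm loc}$, and so in $L^5_{\rm loc}$. Any limit is an $L^6$ solution of the limiting Duhamel equation with zero data, and therefore vanishes.

Next we locate a concentration of $w_n$. The map $(\xi,\eta)\mapsto(\xi-\eta,\varpi_n(\xi)-\varpi_n(\eta))$ is injective off the diagonal, with Jacobian comparable to $|\xi-\eta|$. The Hausdorff-Young inequality for $|V_nf|^2$ gives
\begin{equation}\label{HY}
\|V_nf\|_{2q}^{2q'}\lesssim\iint|\widehat f(\xi)\widehat f(\eta)|^{q'}|\xi-\eta|^{1-q'}d\xi\,d\eta,\qquad q\geq2 .
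\end{equation}
Let $h=|\widehat f|^{3/2}$ and $h_*=\sup_K|K|^{-1/4}\int_Kh$, the supremum being over intervals. Splitting the integral at an optimal radius gives $|\cdot|^{-1/2}*h\lesssim h_*^{2/3}(\mathcal Mh)^{1/3}$, where $\mathcal M$ is the maximal operator. So \eqref{HY} with $q=3$ gives $\|V_nf\|_6^3\lesssim h_*^{2/3}\|f\|_{L^2}^2$. Consequently, if $\|f\|_{L^2}\lesssim1$ and $\|V_nf\|_6\gtrsim1$, a definite part of the mass of $f$ lies in a set $\{\xi\in K:|\widehat f|\leq C|K|^{-1/2}\}$. Removing such parts repeatedly, we write $f$ as a sum of boundedly many functions $g$ with $|\widehat g|\leq C|K|^{-1/2}1_K$, plus a remainder whose free evolution is as small as we like in $L^6$.

Choose an interval $J_n$ on which $\|w_n\|_6$ equals a small fixed $\eta_1$. On $J_n$, $w_n$ differs from a free solution by $O(\eta_1^5)$ in $L^6$. Hence $\iint_{J_n\times\R}|w_n|^5|V_ng_n|\gtrsim1$ for some $g_n$ as above. By the symmetries we may take $K=[0,1]$. Then $V_ng_n$ is bounded and Lipschitz, and it is bounded in $L^5$ by \eqref{HY}, all uniformly in $n$. So it is small in $L^6$ outside boundedly many unit squares.Thus $\iint1_{J_n}|w_n|^5\gtrsim1$ on one of these squares. Translate so that this square is near the origin and $0\in J_n$. By (ii), $w_n(0)\rightharpoonup f\neq0$ along a subsequence.

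Let $a\in L^6(\R^2)$ be Dodson's solution with data $f$, and let $b_n$ solve \eqref{NLS} for $\varpi_n$ with data $w_n(0)-f$. Since $\limsup M[b_n]\leq M_c-M[f]$, the $b_n$ are global and bounded in $L^6$ for large $n$. By (ii), $\|ab_n\|_3\to0$. Together with (i), this shows that $a+b_n$ satisfies the Duhamel equation of $w_n$ up to $o(1)$ in $L^6$. By stability $\|w_n\|_6$ is bounded, a contradiction.
\end{proof}

\subsection{The reduced equation}
Fix $\xi_0>0$ and let $O_*=(0.9\xi_0,1.1\xi_0)$. A \emph{cutoff} is a function $m\in C_c^\infty(O_*)$ with $0\leq m\leq1$. We write $m\prec\widetilde m$ if $\widetilde m=1$ on the support of $m$.

\begin{lem}\label{red}
There are a quintic form $\C$ in $u$ with $C_c^\infty$ symbol and an integer $n_0$ such that, for all cutoffs $m\prec\widetilde m$,
\begin{equation}\label{redeq}
(\partial_t+D^\alpha\partial_x)P_m(u+\C)+10|P_{\widetilde m}u|^4\partial_xP_mu=\mathsf e,\qquad\|\mathsf e\|_{8/7}\lesssim(1+\|m\|_{C^{n_0}}+\|\widetilde m\|_{C^{n_0}})^5 .
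\end{equation}
Moreover $\C\in L^2_{t,x}\cap L^\infty_{t,x}$, and $\|\C(t)\|_{L^2_x}\to0$ as $t\to\infty$.
\end{lem}
\begin{proof}
Let $\mathcal L=\{|\xi_1|=\dots=|\xi_5|\}$. If $q\in C_c^\infty(\R^5\setminus\{0\})$ vanishes on $\mathcal L$, then $q=\sum_{i=2}^5(\xi_1^2-\xi_i^2)q_i$ with $q_i\in C_c^\infty$, since these four quadratic functions have independent differentials on $\mathcal L\setminus\{0\}$. By Lemma \ref{wr} with $\beta=2$, the quintic form in $u$ with symbol $q(\xi/\mu)$ then has $L^{8/7}$ norm at most
\begin{equation}\label{87}
C_q\,\mu^{-\alpha/2}\B^{1/2}\|u\|_8^3 .
\end{equation}
Here $C_q$ depends on the support and on finitely many derivatives of $q$.

At a point of $\mathcal L$ with $|\xi_i|=\tau$, the sum $\Sigma=\sum\xi_i$ is an odd multiple of $\tau$. So \eqref{87} applies to $P_{\leq\mu/8}(u_{\leq\mu}^5-u_{\leq\mu/2}^5)$. Summing over $\mu>\mu_1$, with a fixed $\mu_1\geq16\xi_0$, we may replace $u^5$ by $u_{\leq\mu_1}^5$ in the equation for $P_mu$.

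At the points of $\mathcal L$ with $\Sigma=n\tau\in\overline{O_*}$ and $n\in\{3,5\}$, we have
\[
\Omega:=\omega(\Sigma)-\sum\omega(\xi_i)=(n^{1+\alpha}-n)\tau^{1+\alpha}\neq0 .
\]
Let $\chi\in C_c^\infty$ be symmetric, equal to $1$ at these points and supported close to them. Let $\C$ have symbol $\chi\Sigma/\Omega$. Then $(\partial_t+D^\alpha\partial_x)\C$ is the form with symbol $i\chi\Sigma$, plus terms $L(u^5,f,f,f,f)$ with $f=u_{\leq\mu_1}$. The latter lie in $L^{8/7}$, since $u^5\in L^{8/5}$ and $f\in L^{16}$.

The remaining quintic terms in $\mathsf e$ have a symmetrized symbol that vanishes on $\mathcal L$. For $\Sigma=3\tau,5\tau$ this is the choice of $\chi$, and for $\Sigma=\tau$ it follows from $\binom52=10$ and $m\widetilde m=m$. So \eqref{87} proves \eqref{redeq}.

Finally, $\C=L(f,f,f,f,f)$ with $f\in L^8\cap L^\infty$. By the equation, $\|f(t)\|_{L^8_x}^8$ is integrable together with its derivative. Hence it tends to $0$, and so does $\|f(t)\|_{L^\infty_x}$, by Bernstein's inequality. This gives the claims about $\C$.
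\end{proof}

\begin{proof}[Proof of Proposition \ref{quint}]
All terms in \eqref{redeq} have frequencies in $[\xi_0/2,3\xi_0/2]$. By Bernstein's inequality, the $L^{8/7}_{t,x}$ norm of $\mathsf e$ therefore controls the dual Strichartz norm $L^{8/7}_tL^{4/3}_x$.

\underline{Step 1}: \emph{The frequency distribution converges.} Let $w=P_m(u+\C)$. By \eqref{redeq},
\[
\frac d{dt}\|w\|_{L^2_x}^2=2\operatorname{Re}\!\int\bar w\,\mathsf e+10\int|P_mu|^2\partial_x|P_{\widetilde m}u|^4-20\operatorname{Re}\!\int\overline{P_m\C}\,|P_{\widetilde m}u|^4\partial_xP_mu .
\]
Each term is integrable in time. For the second one we use $\partial_x|P_{\widetilde m}u|^2\in L^2_{t,x}$, which follows from $\B<\infty$. So $\|P_mu(t)\|_{L^2_x}$ converges for every cutoff $m$. It follows that $|\widehat u(t,\xi)|^2d\xi$ converges vaguely on $O_*$ to a finite measure $\mathfrak m$.

\underline{Step 2}: \emph{Frequencies of small mass.} We claim that there is $\eta_0>0$ such that, if $O\Subset O_*$ is open and $\mathfrak m(\overline O)\leq\eta_0^2$, then $P_mu\in L^6_{t,x}$ for all $m\in C_c^\infty(O)$.

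Choose cutoffs $m\prec m_0\prec m_1\prec\cdots$ supported in $O$, with $\|m_n\|_{C^{n_0}}\leq C'2^{n_0n}$. For large $T$ we have $\|P_{m_n}(u+\C)(t)\|_{L^2_x}\lesssim\eta_0$ for all $n$ and all $t\geq T$. Let $X_n=\|P_{m_n}u\|_{L^6([T,T']\times\R)}^6$. Divide $[T,T']$ into $O(1+X_{n+1})$ intervals $J$ on which $P_{m_{n+1}}u$ is small in $L^6$. By \eqref{redeq} and the Strichartz estimates,
\[
\|P_{m_n}u\|_{L^6(J\times\R)}\lesssim\eta_0+\|\mathsf e_n\|_{L^{8/7}(J\times\R)}+\|P_{m_n}\C\|_{L^6(J\times\R)} .
\]
Summing the sixth powers gives $X_n\leq C\eta_0^6X_{n+1}+C''2^{30n_0n}$, where $C$ is independent of the cutoffs and $C''$ is independent of $n$ and $T'$. For fixed $T'$, the $X_n$ are bounded by Bernstein's inequality. If $C\eta_0^62^{30n_0}\leq\frac12$, iteration gives $X_0\leq2C''$ for every $T'$. This proves the claim.

\underline{Step 3}: \emph{Frequencies near $\xi_0$.} For small $r$, let $m=\varphi((\xi-\xi_0)/r)$ and $\widetilde m=\varphi((\xi-\xi_0)/2r)$. The set $\{0<|\xi-\xi_0|\leq5r\}$ has $\mathfrak m$-measure tending to $0$ with $r$. So Step 2 gives $P_{\widetilde m-m}u\in L^6_{t,x}$.

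Let $\varpi$ agree with $\omega$ for $|\xi-\xi_0|\leq20r$, and continue it as a $C^2$ function with constant second derivative on each side. By \eqref{redeq} and $\|(\partial_x-i\xi_0)w\|_6\lesssim r\|w\|_6$, the function $w=P_m(u+\C)$ satisfies
\[
i\partial_tw=P_\varpi w+10\xi_0|w|^4w+i\mathsf e+\mathsf e',\qquad\|\mathsf e\|_{8/7}+\|\mathsf e'\|_{6/5}\leq(Cr+o(1))(1+\|w\|_6^5)
\]
on $[T,T']\times\R$. Here $o(1)\to0$ as $T\to\infty$ for fixed $r$, uniformly in $T'$.

After a change of time and amplitude that depends only on $\xi_0$, the unperturbed equation is \eqref{NLS} with $|\varpi''-2|\lesssim r$. The mass of $w(T)$ is bounded independently of $r$ and $T$. Choose $r$ small and then $T$ large. Lemma \ref{nls}, stability and continuity in $T'$ give $w\in L^6([T,\infty)\times\R)$. By the Strichartz estimates $V_\alpha(-t)w(t)$ converges in $L^2$, and hence so does $V_\alpha(-t)P_mu(t)$.

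Since $\xi_0>0$ was arbitrary and $u$ is real, a finite covering of the spectrum of $u_\lambda$ completes the proof.
\end{proof}

\end{document}
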